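\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\sk}{\boldsymbol{\delta}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\om}{\omega}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Long-Range Intensity Correlations and Coherent Backscattering for the Random Helmholtz Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
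\maketitle

\begin{abstract}
We consider the three-dimensional Helmholtz equation in a weakly random, weakly absorbing medium, with no paraxial or white-noise approximation. We prove a central limit theorem for the fluctuations of the Wigner transform of the field around its mean, and we identify the limit as the solution of a Boltzmann--Langevin equation. The result includes all orders of scattering and extends into the diffusive regime. There we obtain the long-range intensity correlation $3/(2k_0^2\ell_{\rm tr}|x-x'|)$ predicted by mesoscopic physics, which the Gaussian summation rule does not capture. The same analysis gives the coherent backscattering cone and its enhancement factor of two.
\end{abstract}

\section{Introduction}

A wave that has crossed a random medium forms a speckle pattern. Imaging and communication schemes reduce this noise by averaging a quadratic function of the field, such as the intensity or the Wigner transform, over a detector. The mean of the measurement is described by radiative transfer. Its signal-to-noise ratio is determined by the fourth-order moments of the field at points spread over the whole detector.

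The basic model is the Helmholtz equation $\Delta u+k_0^2n^2(x)u=-f$ in $\RR^3$, with a random index of refraction $n$. Garnier and S\o lna \cite{GS16} computed the fourth-order moments for its white-noise paraxial approximation in the scintillation regime. They established the Gaussian summation rule at nearby points, and deduced the variance of the Wigner transform smoothed over a finite number of speckle grains. Bal and Nair obtained Gaussian statistics of all orders for that model \cite{BN1} and for the paraxial equation \cite{BN2}; see also \cite{GK}. These results are local. When the detector is as large as the mean free path, the number of grains diverges, and corrections that are negligible for each pair of points can add up to the leading part of the variance.

Physicists have known since the 1980s that this does happen. Diagrammatic calculations \cite{SC,FKLS} predict an intensity correlation, called $C_2$, which decays like the inverse of the distance, far beyond the range of the field correlation. It was recast as a diffusion equation with a Langevin current in \cite{ZS,PS}, and as a transport equation with a Langevin source in \cite{AAS}. A second effect missed by radiative transfer is coherent backscattering \cite{AL,WM,AWM}: the multiply scattered intensity is doubled in the direction opposite to the incident beam. We refer to \cite{AM} for an account of both.

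The mathematical results are of two kinds. For the Schr\"odinger equation with a time-independent potential, the mean Wigner transform is known to follow a kinetic equation \cite{EY} and then a diffusion equation \cite{ESY}. Self-averaging has been proved on the lattice, at the kinetic scale in \cite{Chen} and for the resolvent at diffusive scales in \cite{BDH}. These are laws of large numbers. The fluctuations themselves have been studied for media that are white or Markovian in the evolution variable \cite{BP,KPR,KR}, and for the single-scattering term \cite{BLP}. Enhanced backscattering has been derived in the white-noise paraxial regime \cite{GS09}. To our knowledge, none of the three predictions (the Langevin equation, the long-range correlation, and the cone) has been proved for the full equation in three dimensions.

We prove the three of them here, in the weak-coupling limit, for an isotropic Gaussian medium. The main result is Theorem \ref{thm:main}. It states that the Wigner transform has Gaussian fluctuations of relative size $1/(k_0\ell)$, where $\ell$ is the mean free path, and it gives their covariance. Since there are no closed moment equations, we proceed differently. We combine the balance law for the wave energy in phase space with a Gaussian integration by parts. This expresses the fluctuation as a Skorokhod integral of a \emph{local} quadratic function of the field. The long-range part of the fourth-order moment is thereby reduced to its short-range part and to certain crossed terms. These terms turn out to be negligible for the Wigner transform, and they produce the cone for the backscattered amplitude.

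Several tools are borrowed. The normal approximation uses the second-order Poincar\'e inequality of \cite{Cha,NPR}, as in stochastic homogenization \cite{DFG}. The local estimate of the Green's function follows the strategy of Black, Drogin, and Hern\'andez \cite{BDH}: dispersive bounds are proved at stronger absorption, transferred by the resolvent identity, and combined with Gaussian concentration and a self-consistent equation. The notation $\prec$ and the use of self-improving bounds come from random matrix theory \cite{EKYY}. We prove all the estimates on the wave field that we need.

The paper is organized as follows. Section \ref{sec:model} presents the model and Section \ref{sec:main} the results. Section \ref{sec:green} collects the a priori estimates, which are proved in Appendix \ref{app}. The transport identity is derived in Section \ref{sec:id}. Sections \ref{sec:mom} and \ref{sec:cross} treat the local moments and the crossed terms. The three theorems are proved in Sections \ref{sec:wig}, \ref{sec:int}, and \ref{sec:cbs}.

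\section{The Random Helmholtz Model}
\label{sec:model}

We choose the unit of length so that $k_0=1$ and consider
\begin{equation}
\label{eq:helm}
\Delta u+\big(1-\sqrt\eps\,V(x)+i\eps a\big)u=-f,\qquad f(x)=\eps F(\eps x)e^{i\om_0\cdot x},\qquad x\in\RR^3 .
\end{equation}
The field $V$ is the convolution of a real Gaussian white noise with a nonzero, real, radial function $\rho\in C_c^\infty(\RR^3)$. Its covariance is $R=\rho*\rho$, and we fix $r_0$ such that $\rho$ is supported in the ball $B(0,r_0/2)$. The mean free path is of order $1/\eps$, and the absorption length is $1/(\eps a)$, with $0<a\le a_0$. The source emits a wide beam in the direction $\om_0\in\Sp$. Both $a$ and $F$ may depend on $\eps$, provided that
\begin{equation}
\label{eq:F}
\|\partial^jF\|_\infty\le C_j\ \mbox{ for all multi-indices }j,\qquad {\rm supp}\,F\subset B(0,C_0/a).
\end{equation}

We write
$$
\lambda=\sqrt\eps,\quad L=1/\eps,\quad \eta=\eps a,\quad z=1+i\eta,\quad H=-\Delta+\lambda V,\quad G=(H-z)^{-1}.
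$$
For each $\nu>0$ the variable $N_\nu=1+\sup_x\la x\ra^{-\nu}|V(x)|$ has finite moments of all orders, where $\la x\ra=(1+|x|^2)^{1/2}$. Hence $H$ is almost surely essentially self-adjoint on $C_c^\infty$ \cite[Theorem X.38]{RS}, and $u=Gf$ is the unique solution in $L^2$. Our conventions are $\la v,w\ra=\int\bar vw$ and $\hat v(\xi)=\int e^{-i\xi\cdot x}v(x)dx$.

Let $\cA$ be the space of smooth functions $A(r,\xi)$ on $\RR^3\times\RR^3$ that are bounded together with all their derivatives. Let $A^w$ be the Weyl quantization of $A(\eps x,\xi)$. The Wigner transform and its smoothed version are
\begin{gather*}
W^\eps(r,\xi)=\int e^{-i\xi\cdot s}u\Big(\frac r\eps+\frac s2\Big)\bar u\Big(\frac r\eps-\frac s2\Big)ds,\\
W^\eps(A)=\frac1{(2\pi)^3}\iint A\,W^\eps\,dr\,d\xi=\eps^3\la u,A^wu\ra .
\end{gather*}
For $A=A(r)$ this is the averaged intensity $\int A(r)|u(r/\eps)|^2dr$.

We next define the transport quantities. Let $G_0(x)=e^{i|x|}/(4\pi|x|)$, so that $\Im G_0(x)=(16\pi^2)^{-1}\int_{\Sp}e^{i\om\cdot x}d\om$. Set
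\begin{gather*}
\sigma=\widehat{RG_0}(\om_0),\qquad \gamma=\frac{a-i\sigma}2,\qquad P(\om,\om')=\frac{\hat R(\om-\om')}{16\pi^2},\\
\Sigma=\int_{\Sp}P(\om,\om')d\om'=\Im\sigma,\qquad \Sigma_{\rm tr}=\int_{\Sp}P(\om,\om')(1-\om\cdot\om')d\om'.
\end{gather*}
The kernel $P$ is positive almost everywhere, because $\hat R=\hat\rho^{\,2}$ is radial and analytic. Let $\cP$ be the operator on the sphere with kernel $P$, and let
$$
\cL=\om\cdot\nabla_r+a+\Sigma-\cP,\qquad \cL^*=-\om\cdot\nabla_r+a+\Sigma-\cP .
$$
The Neumann series in $\cP$ shows that these operators have positive inverses, of norm at most $1/a$ on every $L^p(\RR^3\times\Sp)$. The coherent amplitude $\alpha$ and the incoherent specific intensity $I$ are
\begin{equation}
\label{eq:alpha}
\alpha(r)=\frac i2\int_0^\infty e^{-\gamma\tau}F(r-\tau\om_0)d\tau,\qquad \cL I=P(\om,\om_0)|\alpha(r)|^2 .
\end{equation}
The same series, with an exponential weight, shows that $I$ and $\nabla_rI$ are bounded by $Ca^{-1}e^{-a|r|/2}$. The total specific intensity is the measure
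$$
\mathcal I(r,d\om)=|\alpha(r)|^2\delta_{\om_0}(d\om)+I(r,\om)d\om .
$$

\section{Main Results}
\label{sec:main}

For a real $A\in\cA$, define $b$ on $\RR^3\times\Sp$ and $b_0,\beta$ on $\RR^3$ by
\begin{equation}
\label{eq:b}
\cL^*b=A|_{|\xi|=1},\qquad b_0(r)=b(r,\om_0),\qquad \beta(r)=-\frac i2\int_0^\infty e^{-\bar\gamma\tau}(b_0F)(r+\tau\om_0)d\tau ,
\end{equation}
and set
\begin{align}
\nonumber
\cV(A)={}&\frac14\iiint\hat R(\om-\om')\big(b(r,\om)-b(r,\om')\big)^2I(r,\om)I(r,\om')\,d\om\,d\om'dr\\
\nonumber
&+\frac12\iint\hat R(\om-\om_0)\big|\alpha(r)\big(b(r,\om)-b_0(r)\big)+\beta(r)\big|^2I(r,\om)\,d\om\,dr\\
&+\hat R(0)\int\big(\Im(\bar\alpha\beta)\big)^2dr .
\label{eq:V}
\end{align}

\begin{thm}
\label{thm:main}
There is a numerical constant $c_0>0$ with the following property. Let $\eps^{c_0}\le a\le a_0$, let $A\in\cA$ be real, and let
$$
Z^\eps(A)=\eps^{-1}\big(W^\eps(A)-\EE W^\eps(A)\big).
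$$
Then, for $\eps$ small enough and all $t\in\RR$,
\begin{gather}
\label{eq:t1}
\Big|\EE W^\eps(A)-\iint A(r,\om)\,\mathcal I(r,d\om)\,dr\Big|\le C\eps^{c_0},\\
\label{eq:t2}
\big|\EE[Z^\eps(A)^2]-\cV(A)\big|\le C\eps^{c_0},\qquad
\big|\EE e^{itZ^\eps(A)}-e^{-t^2\cV(A)/2}\big|\le Ct^2\eps^{c_0}.
\end{gather}
The constant $C$ depends only on $\rho$, $a_0$, the constants in (\ref{eq:F}), and bounds on $A$ and its derivatives.
\end{thm}

Since $Z^\eps$ is linear in $A$, for fixed $a$ and $F$ its finite-dimensional distributions converge to those of a centered Gaussian field $Z$ with variance $\cV$. Formula (\ref{eq:V}) says that $Z$ solves a Boltzmann--Langevin equation $\cL Z=\Xi$. For test functions $b$ that vanish on the support of the source we have $\beta=0$, and
$$
\EE[\Xi(b)^2]=\frac14\iiint\hat R(\om-\om')\big(b(r,\om)-b(r,\om')\big)^2\,\mathcal I(r,d\om)\,\mathcal I(r,d\om')\,dr .
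$$
Away from the source the noise is therefore white in space, it conserves energy, and its variance is quadratic in the mean intensity. This is the form proposed in \cite{AAS}. The terms with $\beta$ describe the fluctuations of the power that the source delivers to the medium.

The second result concerns the diffusive regime $a\to0$, in which the source and the detector extend over $a^{-1/2}$ mean free paths. Let
$$
D=\frac1{3\Sigma_{\rm tr}},\qquad \cG(y)=\frac{e^{-|y|/\sqrt D}}{4\pi D|y|},
$$
so that $\cG$ is the Green's function of $1-D\Delta$.

\begin{thm}
\label{thm:C2}
Let $\eps\to0$ and $a\to0$ with $a\ge\eps^{c_0}$. Let $F(r)=\sqrt aF_0(\sqrt a\,r)$ with $F_0\in C_c^\infty$, and set
$$
J^\eps(y)=\Big|u\Big(\frac y{\eps\sqrt a}\Big)\Big|^2,\qquad S=\frac{\Sigma|F_0|^2}{|\sigma|^2},\qquad N=\cG*S .
$$
For every real $\varphi\in C_c^\infty(\RR^3)$ we have $\EE\int\varphi J^\eps\to\int\varphi N$. The variable
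$$
\frac1{\eps a^{1/4}}\int\varphi\,(J^\eps-\EE J^\eps)\,dy
$$
converges in law, with convergence of the variance, to a centered Gaussian variable with variance $\iint\varphi(y_1)\varphi(y_2)\mathcal K(y_1,y_2)dy_1dy_2$, where
\begin{align}
\nonumber
\mathcal K(y_1,y_2)={}&\pi\big(N(y_1)^2+N(y_2)^2\big)\cG(y_1-y_2)\\
&+2\pi D\int|\nabla N(y)|^2\cG(y-y_1)\cG(y-y_2)dy .
\label{eq:K}
\end{align}
\end{thm}

Near the diagonal, $\mathcal K\sim N^2/(2D|y_1-y_2|)$. In the original variables the transport mean free path is $\ell_{\rm tr}=1/(\eps\Sigma_{\rm tr})$. With $k_0$ restored, the normalized covariance $\eps^2\sqrt a\,\mathcal K/N^2$ thus behaves like
$$
\frac{3}{2k_0^2\,\ell_{\rm tr}\,|x_1-x_2|},
$$
which is the $C_2$ correlation. For comparison, a formal use of the Gaussian summation rule, with a field correlation that dies out over a mean free path, predicts a variance of order $\eps^2a^{3/2}$ for $\int\varphi J^\eps$. The true variance is larger by a factor of order $1/a$.

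The third result concerns the amplitude of the field in the direction $-(\om_0+\eps q)$, measured with the aperture of the source:
$$
\mathcal S^\eps(q)=\eps\int e^{i\eps q\cdot x}f(x)u(x)dx,\qquad q\perp\om_0 .
$$

\begin{thm}
\label{thm:cbs}
Fix $a>0$, $F\ne0$, and $q\perp\om_0$. Then
$$
\EE|\mathcal S^\eps(q)|^2\stackrel{\eps\to0}{\longrightarrow}\hat R(2\om_0)\int|\alpha|^4dr+\Lambda(0)+\Lambda(q),
$$
where
$$
\Lambda(q)=\iint e^{-iq\cdot r}|\alpha(r)|^2\hat R(\om+\om_0)\,\cL^{-1}\big[P(\cdot,\om_0)e^{iq\cdot r}|\alpha|^2\big](r,\om)\,d\om\,dr .
$$
Moreover $\Lambda(0)>0$, and $\Lambda(q)\to0$ as $|q|\to\infty$.
\end{thm}

The first term is single scattering, and $\Lambda(0)$ is the multiple scattering given by radiative transfer. The last term doubles the multiple scattering at $q=0$. It forms a cone of angular width of order $1/(k_0\ell)$.

\section{The Green's Function and the Mean Field}
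\label{sec:green}

\subsection{Notation}
We put $\theta=\eps^{1/6}$. The letter $Q$ stands for a numerical power of $1+1/a$, and $c$ for a positive numerical constant. Both may change from line to line. Only finitely many values occur, so $c_0$ can be chosen at the end in such a way that $Q\eps^c\lesssim\eps^{2c_0}$ in every instance.

For a random quantity $X$ and a deterministic $K>0$, we write $X\prec K$ or $X=O_\prec(K)$ if
$$
\|X\|_{L^p(\Omega)}\le C_{p,\nu}\,\eps^{-\nu}K\qquad\mbox{for all }p<\infty,\ \nu>0,
$$
uniformly in $\eps$, $a$, and the spatial variables. This relation is preserved by products and integrals. The variables $s,s',s_j$ denote \emph{shifts}. Constants may grow polynomially with the shifts, which will only be integrated against rapidly decaying weights. We use three further rules.

(P1) If $X(x)\prec K$ and $X(x)\prec\eps^{-C}K\la\eta x\ra^{-n}$ for all $n$, then $X(x)\prec K\la\eta x\ra^{-n}$ for all $n$. This follows by interpolation.

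(P2) Let $X,Y\ge0$ be random functions with $X\prec K$ and $\int Y\prec K'$. If $\int\|Y\|_{L^p(\Omega)}\le C_p\eps^{-C}K'$ for all $p$, then $\int XY\prec KK'$. Indeed, the part where $X\le\eps^{-\nu}K$ is at most $\eps^{-\nu}K\int Y$. By Markov's inequality, $X1_{X>\eps^{-\nu}K}\prec\eps^nK$ for every $n$, and Minkowski's inequality handles the other part. In our applications the last assumption on $Y$ always follows from (\ref{eq:crude}) below.

(P3) If $\|v\|_2\prec K$ and $\|\la\cdot-x_0\ra^2v\|_2\prec\eps^{-C}K$, then $\|Vv\|_2\prec K$. By stationarity we can take $x_0=0$. We then use $|V|\le N_\nu\la x\ra^\nu$ and H\"older's inequality.

We write $v^\sharp(x)=\|v\|_{L^2(B(x,r_0))}$. The Cauchy--Schwarz inequality and Fubini's theorem give
\begin{equation}
\label{eq:sharp}
\|\rho*(vw)\|_2\lesssim\|v^\sharp w\|_2=\|vw^\sharp\|_2,\qquad \|v\,(\rho*h)\|_2\lesssim\|v^\sharp h\|_2,\qquad \|v^\sharp\|_2\lesssim\|v\|_2 .
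\end{equation}
If $K$ is an operator with kernel $K(x,y)$, then $R\circ K$ is the operator with kernel $R(x-y)K(x,y)$. The kernel of $G$ is symmetric. We put $g_y=G(\cdot,y)$, and we write $v^+=v$ and $v^-=\bar v$.

Finally, $\|A\|_*$ is the $C^{n_0}$ norm of a symbol, where $n_0$ is a large numerical constant. The semiclassical Calder\'on--Vaillancourt theorem \cite[Theorem 4.23]{Zw} gives
\begin{equation}
\label{eq:CV}
\|A^w\|_{\rm op}\lesssim\sup|A|+\eps^{1/2}\|A\|_* .
\end{equation}
Since $[x,A^w]=i(\nabla_\xi A)^w$, the operator $A^w$ is also bounded on polynomially weighted $L^2$ spaces.

\subsection{A Priori Estimates}
\begin{proposition}
\label{prop:ap}
For every $n$,
\begin{gather}
\label{eq:crude}
G(x,y)\prec\eta^{-2}|x-y|^{-1}\la\eta(x-y)\ra^{-n},\\
\label{eq:local}
\|g_y\|_2\prec QL^{1/2},\qquad \|g_y^\sharp G\|_{\rm op}\prec Q\theta L,\qquad \Theta(x,y):=G(x,y)-G_0(x-y)\prec Q\theta,\\
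\label{eq:sup}
u(x)\prec Q\la\eta x\ra^{-n},\qquad \|u^\sharp\|_\infty\prec Q .
\end{gather}
If a random function $\phi$ satisfies $\phi(x)\prec\eps^{-C}\la x-x_0\ra^{-2}$ and $\|\phi\|_3\prec K$ with $K\ge1$, then
\begin{equation}
\label{eq:op}
\|\phi G\|_{\rm op}\prec QL^{1/2}K .
\end{equation}
\end{proposition}

The proof is given in Appendix \ref{app}. We also have the deterministic bounds $\|f\|_2\lesssim QL^{1/2}$ and $\|u\|_2\le\|f\|_2/\eta\lesssim QL^{3/2}$.

Let $\kappa^2=z+\eps\sigma$ with $\Im\kappa>0$, and let $M=(-\Delta-\kappa^2)^{-1}$. Then $\|M\|_{\rm op}\le1/\eta$. The function $m_y(x)=e^{i\kappa|x-y|}/(4\pi|x-y|)$ is the kernel of $M$, and $\|m_y\|_2\lesssim QL^{1/2}$. Put $n(u)=L^{3/2}$ and $n(g_y^\pm)=n(m_y)=L^{1/2}$. For $v\in\{u,g_y,m_y\}$ we have
\begin{equation}
\label{eq:shell}
\|(\Delta+1)v\|_{H^{-2}}\prec Q\lambda\,n(v),\qquad \|(R\circ G-\sigma)v\|_2\prec Q\theta\,n(v).
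\end{equation}
The first bound follows from the equation solved by $v$ and (P3). For the second, the radial function $\widehat{RG_0}-\sigma$ vanishes on the unit sphere, so that
\begin{equation}
\label{eq:RG}
R\circ G-\sigma=R\circ\Theta+e_0(-i\nabla)(\Delta+1),\qquad\mbox{with }\la\xi\ra^2e_0\in\cA .
\end{equation}
We then apply (P2) to $|(R\circ\Theta)v(x)|\le\|R(x-\cdot)\Theta(x,\cdot)\|_2\,v^\sharp(x)$. The proof of (\ref{eq:shell}) does not use (\ref{eq:sup}).

\subsection{Gaussian Calculus}
Let $\DD$ be the Malliavin derivative with respect to the white noise, with values in $L^2(\RR^3)$. Let $\sk$ be its adjoint, the Skorokhod integral. Both are extended complex-linearly. We use the following facts \cite{Nua,NP}. The $L^p$ Poincar\'e inequality shows that $\|\DD X\|_2\prec K$ implies $X-\EE X\prec K$. Meyer's inequality shows that $\|h\|_2+\|\DD h\|_{\rm HS}\prec K$ implies $\sk(h)\prec K$. Finally, $\EE\sk(h)=0$ and
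\begin{equation}
\label{eq:iso}
\EE|\sk(h)|^2=\EE\|h\|_2^2+\EE\iint\DD_xh(y)\,\DD_y\bar h(x)\,dx\,dy .
\end{equation}

Shifting the noise by $h\in L^2$ adds the bounded function $V_h=\rho*h$ to $V$. Hence $G$ is analytic in this direction, with derivative $-\lambda GV_hG$. In particular,
\begin{equation}
\label{eq:Du}
\DD u(x)=-\lambda\rho*(g_xu),\qquad \DD G(x,y)=-\lambda\rho*(g_xg_y).
\end{equation}
By (\ref{eq:crude}), the functionals below and their derivatives have moments of all orders. They therefore belong to the Malliavin--Sobolev spaces \cite[Chapter 5]{Bog}, and the exchanges of integrals are legitimate. For a random function $j$, the product rule for $\sk$ reads
\begin{equation}
\label{eq:ibp}
\int Vj\,dx=\sk(\rho*j)+\iint\rho(x-y)\DD_yj(x)\,dx\,dy .
\end{equation}
To evaluate the last term, we note that for a deterministic operator $B$,
\begin{equation}
\label{eq:contr}
\int\rho(x-y)\DD_y(Bu)(x)dy=-\lambda\big[(R\circ(BG))u\big](x).
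\end{equation}

The next lemma is a form of the second-order Poincar\'e inequality \cite{Cha,NPR}.

\begin{lemma}
\label{lem:gauss}
Let $X_1,\dots,X_4$ be centered, with $\|\DD X_j\|_2\prec Q$ and $\|\DD^2X_j\|_{\rm op}\prec Q\theta$. Then their moments of order three and four obey Wick's formula up to $O_\prec(Q\theta)$. If $X_1$ is real, then $\EE e^{itX_1}-e^{-t^2\EE[X_1^2]/2}\prec Q\theta t^2$.
\end{lemma}

\begin{proof}
Let $\Gamma_j=\int_0^\infty e^{-\tau}\int\DD_yX_j\,\mathsf P_\tau\DD_yX_1\,dy\,d\tau$, where $\mathsf P_\tau$ is the Ornstein--Uhlenbeck semigroup. Gaussian integration by parts gives $\EE[X_1\phi(X)]=\sum_j\EE[\Gamma_j\partial_j\phi(X)]$ \cite[Section 2.9]{NP}, and in particular $\EE\Gamma_j=\EE[X_1X_j]$. Mehler's formula gives $\|\DD\Gamma_j\|_2\prec Q\theta$, so that $\Gamma_j-\EE\Gamma_j\prec Q\theta$. We obtain the first claim with $\phi=X_2X_3$ and $\phi=X_2X_3X_4$. With $\phi=e^{itX_1}$ we find that the characteristic function $\chi$ satisfies $\chi'(t)=-t\EE[X_1^2]\chi(t)+O_\prec(Q\theta|t|)$, which gives the second claim.
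\end{proof}

\subsection{The Mean Field}
We have $(-\Delta-\kappa^2)u=f-\lambda Vu-\eps\sigma u$. For a deterministic $f_1$ and $\psi=M^*f_1$, formulas (\ref{eq:ibp}) and (\ref{eq:contr}) give
\begin{equation}
\label{eq:dyson}
\la f_1,u\ra=\la f_1,Mf\ra-\lambda\sk\big(\rho*(\bar\psi u)\big)+\eps\la\psi,(R\circ G-\sigma)u\ra .
\end{equation}
Thus $\EE u-Mf=\eps M\,\EE[(R\circ G-\sigma)u]$.

On functions of the form $\Phi(\eps x)e^{i\om_0\cdot x}$, the operator $\eps M$ acts on $\Phi$ as the Fourier multiplier $(2\om_0\cdot q+\eps|q|^2-ia-\sigma)^{-1}$. This multiplier is bounded by $1/\Sigma$, and it is within $C\eps|q|^2$ of its value at $\eps=0$. The limiting multiplier maps $F$ to $\alpha$, and its complex conjugate maps $b_0F$ to $\beta$. Using (\ref{eq:shell}) we obtain
\begin{equation}
\label{eq:mean}
\big\|\EE u-\alpha(\eps x)e^{i\om_0\cdot x}\big\|_2\prec Q\theta L^{3/2}.
\end{equation}

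We also need that expectations vary slowly. We call \emph{monomial} a function
$$
\phi(x)=\chi(\eps x)\,U_1(x+s_1)\,U_2(x+s_2),\qquad U_j\in\{u,\ e^{i\om_0\cdot x},\ \bar u,\ e^{-i\om_0\cdot x}\},
$$
in which at least one $U_j$ is random, and $\chi$ is deterministic and bounded with all its derivatives. Its \emph{charge} $m\in\{0,\pm2\}$ is obtained by counting $+1$ for a factor of one of the first two types and $-1$ otherwise. Then
\begin{equation}
\label{eq:slow}
\EE\phi(x)=e^{im\om_0\cdot x}\Phi(\eps x),\qquad \partial^j\Phi(r)\prec Q\la ar\ra^{-n}\quad\mbox{for all }j,n .
\end{equation}
Indeed, by stationarity, $e^{-i\om_0\cdot h}u(\cdot+h)$ has the law of the solution with source profile $F(\cdot+\eps h)$. Each derivative of $\Phi$ therefore falls on $\chi$ or on a source profile. The derivatives of $F$ also satisfy (\ref{eq:F}), so (\ref{eq:sup}) applies.

\section{The General Transport Identity}
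\label{sec:id}

A function $b$ on $\RR^3\times\Sp$ is extended to $\RR^3\times\RR^3$ as $\chi_0(|\xi|)b(r,\xi/|\xi|)$, with a fixed real $\chi_0\in C_c^\infty(0,\infty)$ such that $\chi_0(1)=1$. If $\cL^*b=A$, the $r$-derivatives of $b$ are bounded by $1/a$ times those of $A$. The formula
$$
b(r,\om)=\int_0^\infty e^{-(a+\Sigma)\tau}(A+\cP b)(r+\tau\om,\om)d\tau
$$
then gives $\|b\|_{C^n}\lesssim Q\|A\|_{C^n}$ for all $n$.

The operator $B=b^w$ has the kernel $\check b(\eps(x+y)/2,x-y)$, where $\check b$ is the inverse Fourier transform of $b$ in $\xi$ and is a Schwartz function of its second argument. Thus $B$ is a \emph{superposition} of shifts multiplied by slowly varying functions. By this word we always mean an integral over the shifts with a rapidly decaying weight. Freezing the slow variable at $r=\eps(x+y)/2$ gives
\begin{gather}
\label{eq:freeze}
(BG_0^\pm)(x,y),\ (G_0^\pm B)(x,y)=\big(\check b(r,\cdot)*G_0^\pm\big)(x-y)+O\big(\eps\|b\|_*\la x-y\ra\big),\\
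\label{eq:imG}
\big(\check b(r,\cdot)*\Im G_0\big)(x)=\frac1{16\pi^2}\int_{\Sp}b(r,\om)e^{i\om\cdot x}d\om .
\end{gather}

For $u_2=Gf_2$, we call \emph{remainder}, and denote by $\cR(u_1,u_2)$, a finite sum of terms of the two following types.

(R1) The terms $\la u_1,K_1f_2\ra$, $\eps\la u_1,K_2u_2\ra$, and $\lambda\la u_1,K_3Vu_2\ra$. Here the $K_j$ are deterministic operators with symbols in $\cA$, and $K_1$ is bounded from $H^{-2}$ to $L^2$.

(R2) Superpositions of the integrals
$$
\int\Theta^\pm(x,x+s)\,\chi(\eps x)\,\bar u_1(x+s_1)u_2(x+s_2)\,dx .
$$

\begin{proposition}
\label{prop:id}
Let $A,b\in\cA$, with $b$ extended as above. Let each of $f_1,f_2$ be either $f$ or a Dirac mass, and let $u_2=Gf_2$. Assume that one of the following holds:

(i) $u_1=Gf_1$ and $A=\cL^*b$ for $|\xi|=1$;

(ii) $u_1=G^*f_1$ and $A=-\om\cdot\nabla_rb$ for $|\xi|=1$.

\noindent Then
\begin{align}
\nonumber
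\eps\la u_1,A^wu_2\ra={}&\frac1{2i}\big(\la f_1,Bu_2\ra-\la u_1,Bf_2\ra\big)\\
&-\frac\lambda{2i}\,\sk\Big(\rho*\big(\bar u_1Bu_2-\overline{B^*u_1}\,u_2\big)\Big)+\eps\cR(u_1,u_2),
\label{eq:id}
\end{align}
and the remainder satisfies
\begin{equation}
\label{eq:rem}
\cR(u_1,u_2)\prec Q\theta\,(\|A\|_*+\|b\|_*)\,n(u_1)n(u_2).
\end{equation}
\end{proposition}

\begin{proof}
Write $u_1=G_1f_1$. Put $a_1=a$ in case (i) and $a_1=0$ in case (ii). The functions $Bu_2$ and $B^*u_1$ are in the Schwartz class, so we can test the equations for $u_1$ and $u_2$ against them. Since $i[-\Delta,B]=2\eps(\xi\cdot\nabla_rb)^w$, we find
$$
2\eps\la u_1,(\xi\cdot\nabla_rb-a_1b)^wu_2\ra+i\lambda\int V\big(\bar u_1Bu_2-\overline{B^*u_1}\,u_2\big)=i\la f_1,Bu_2\ra-i\la u_1,Bf_2\ra .
$$
We apply (\ref{eq:ibp}) to the integral. By (\ref{eq:contr}), the term that accompanies the Skorokhod integral is
$$
-i\eps\big\la u_1,\big[(R\circ G_1^*)B-B(R\circ G)+R\circ(BG-G_1^*B)\big]u_2\big\ra .
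$$
We substitute $G=G_0+\Theta$. The terms with $\Theta$ are of type (R2). In the other terms we freeze the slow variable at $\eps(x+y)/2$. This changes the kernel by $O(\eps\|b\|_*\la x-y\ra^{-4})$, and the change is of type (R1). In case (ii) we have $G_1^*=G$, and the frozen terms cancel. In case (i), formulas (\ref{eq:freeze}) and (\ref{eq:imG}) show that they add up to $2\eps\la u_1,b_1^wu_2\ra$, where
$$
b_1(r,\xi)=-\Im\widehat{RG_0}(\xi)\,b(r,\xi)+\frac1{16\pi^2}\int_{\Sp}\hat R(\xi-\om')b(r,\om')d\om'.
$$
On the unit sphere, $b_1=(\cP-\Sigma)b$.

This proves (\ref{eq:id}) with $A$ replaced by a symbol that agrees with $A$ for $|\xi|=1$. The difference of the two symbols is $(|\xi|^2-1)e$ with $\la\xi\ra^2e\in\cA$. Its quantization is $e^w(-\Delta-1)$ plus $\eps$ times an operator with symbol in $\cA$. Since $(-\Delta-1)u_2=f_2+i\eta u_2-\lambda Vu_2$, its contribution is of type (R1). Finally, (\ref{eq:rem}) follows from (\ref{eq:CV}), (\ref{eq:local}), (P2), (P3), and $\|f_2\|_{H^{-2}}\lesssim Q\lambda\,n(u_2)$.
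\end{proof}

\section{The Local Moments}
\label{sec:mom}

\subsection{The Second-Order Moments}
Let $\cL^*b=A$ on the sphere, and take expectations in case (i) of (\ref{eq:id}). For $f_1=f_2=f$, we use (\ref{eq:mean}) and find that $\EE W^\eps(A)=\int b_0\Im(\bar F\alpha)dr+O_\prec(Q\theta\|A\|_*)$. By (\ref{eq:alpha}), $\cL\mathcal I=\Im(\bar F\alpha)\delta_{\om_0}$. Therefore
\begin{equation}
\label{eq:EW}
\EE W^\eps(A)=\iint A(r,\om)\,\mathcal I(r,d\om)\,dr+O_\prec(Q\theta\|A\|_*),
\end{equation}
which proves (\ref{eq:t1}).

For two Dirac masses, the boundary term in (\ref{eq:id}) is a value of the kernel of $(BG-G_1^*B)/(2i)$. By (\ref{eq:local}), (\ref{eq:freeze}), and (\ref{eq:imG}), cases (i) and (ii) give respectively
\begin{gather}
\label{eq:GG1}
\eps\,\EE\la g_{y+s},A^wg_y\ra=\frac1{16\pi^2}\int_{\Sp}b(\eps y,\om)e^{i\om\cdot s}d\om+O_\prec(Q\theta\|A\|_*),\\
\label{eq:GG2}
\eps\,\EE\la\bar g_y,A^wg_{y+s}\ra\prec Q\theta(\|A\|_*+\|b\|_*).
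\end{gather}

\subsection{Products with Wave Vector $2\om_0$}
Two unit vectors can add up to $2\om_0$ only if both are equal to $\om_0$. The next lemma is a quantitative version of this remark.

\begin{lemma}
\label{lem:cap}
Let $e\in\Sp$ and $0<\mu<1/10$, and let $\Pi$ be the Fourier projection on $B(e,3\mu)$. Write $[v]=\|(\Delta+1)v\|_{H^{-2}}+\eps\|v\|_2$. Then
$$
\Big|\int e^{-2ie\cdot x}\Phi(\eps x)v_1v_2\,dx\Big|\lesssim\|\la q\ra\hat\Phi\|_1\Big(\|\Pi v_1\|_2\|v_2\|_2+\frac{[v_1]\|v_2\|_2+\|v_1\|_2[v_2]}{\mu^2}\Big).
$$
\end{lemma}

\begin{proof}
The integral equals $(2\pi)^{-6}\iint\hat\Phi(q)\hat v_1(\xi)\hat v_2(\xi')d\xi\,dq$ with $\xi'=2e-\eps q-\xi$. By the Cauchy--Schwarz inequality in $\xi$, the regions $\eps|q|>\mu^2$, $|\xi|>1+\mu^2$, and $|\xi'|>1+\mu^2$ are controlled by the second term. Elsewhere $\xi\cdot e\ge1-2\mu^2$, so that $|\xi-e|^2\le7\mu^2$.
\end{proof}

\subsection{The Moments up to Order Four}
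Let $U_r(y)=\int_{\Sp}e^{i\om\cdot y}\zeta_r(d\om)$, where $\zeta_r$ is a circular complex Gaussian white noise with intensity $I(r,\om)d\om$.

\begin{lemma}
\label{lem:loc}
Consider the two fields
$$
s\mapsto e^{-i\om_0\cdot r/\eps}u(r/\eps+s)\qquad\mbox{and}\qquad s\mapsto\alpha(r)e^{i\om_0\cdot s}+U_r(s).
$$
Their moments of order at most four, with any choice of complex conjugates, differ by $O_\prec(Q\eps^c\la ar\ra^{-4})$.
\end{lemma}

\begin{proof}
Both moments are $O_\prec(Q\la ar\ra^{-8})$, so it suffices to bound their difference by $Q\eps^c$. The second derivative of $u(x)$ in the directions $h,h'$ is $\eps\int g_x(V_hGV_{h'}+V_{h'}GV_h)u$. By (\ref{eq:sharp}) and Proposition \ref{prop:ap},
$$
\|\DD u(x)\|_2\lesssim\lambda\|u^\sharp\|_\infty\|g_x\|_2\prec Q,\qquad \|\DD^2u(x)\|_{\rm op}\lesssim\eps\|g_x^\sharp G\|_{\rm op}\|u^\sharp\|_\infty\prec Q\theta .
$$
In view of Lemma \ref{lem:gauss}, only the moments of order one and two remain to be compared.

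By (\ref{eq:slow}), these moments are Lipschitz functions of $r$ with constant $O_\prec(Q)$. At the cost of an error $Q\tau$, we may average them in $r$ against a smooth approximate identity $\Phi_\tau$ of width $\tau$. For $\EE u$ we then use (\ref{eq:mean}). For $\EE[u\bar u]$ we use (\ref{eq:EW}) with $A=\Phi_\tau(r)e^{i\xi\cdot s}$. The resulting errors are $O_\prec(Q\theta\tau^{-n_0-3})$.

It remains to show that $\EE[\tilde u\tilde u]$ is small, where $\tilde u=u-\EE u$. Let $\chi_\mu(\xi)$ be a smooth cutoff that equals one on $B(\om_0,3\mu)$ and is supported in $B(\om_0,4\mu)$. By (\ref{eq:EW}) and (\ref{eq:mean}),
\begin{align*}
\eps^3\EE\|\chi_\mu^w\tilde u\|_2^2&=\EE W^\eps(\chi_\mu^2)-\eps^3\|\chi_\mu^w\EE u\|_2^2\\
&=\iint\chi_\mu^2I\,d\om\,dr+O_\prec(Q\theta\mu^{-n_0})\prec Q(\mu^2+\theta\mu^{-n_0}).
\end{align*}
Lemma \ref{lem:cap} and (\ref{eq:shell}) now bound the average of $e^{-2i\om_0\cdot r/\eps}\EE[\tilde u\tilde u]$ by $Q\tau^{-4}(\mu+\theta^{1/2}\mu^{-n_0})$. We conclude by choosing first $\mu$, and then $\tau$, as small powers of $\eps$.
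\end{proof}

\section{The Crossed Terms}
\label{sec:cross}

For two shifts $s,s'$ we define the random operators
\begin{equation}
\label{eq:T}
T^\pm\phi(y)=\eps\int G(y,x)\,G^\pm(y+s',x+s)\,\phi(x)\,dx .
\end{equation}
By (\ref{eq:local}), the integrals of the absolute value of the kernel in $x$ and in $y$ are $O_\prec(Q)$. For a monomial $\phi$ this gives $T^\pm\phi(y)\prec Q\la\eta y\ra^{-n}$ and $\|T^\pm\phi\|_2^2\prec QL^3$. We need to improve this bound by a power of $\eps$.

\begin{proposition}
\label{prop:cross}
For every monomial $\phi$,
\begin{equation}
\label{eq:fact}
\EE\big\|T^\pm\phi-(\EE T^\pm)(\EE\phi)\big\|_2^2\prec Q\theta L^3 .
\end{equation}
Moreover $\EE\|T^+\phi\|_2^2\prec Q\eps^cL^3$ for every charge, and $\EE\|T^-\phi\|_2^2\prec Q\eps^cL^3$ if the charge is $\pm2$.
\end{proposition}

\begin{proof}
\emph{Step 1: concentration.} Let $T=T^\pm$, and let $\phi$ be a monomial or a bounded deterministic function. We claim that
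\begin{equation}
\label{eq:conc}
T\phi(y)-\EE[T\phi(y)]\prec Q\theta .
\end{equation}
We estimate the Malliavin derivative. When it falls on $G(y,x)$, it gives $-\eps\lambda\rho*(g_y\,Gk)$, where $k$ is the rest of the integrand and $\|k\|_2\prec QL^{1/2}$. The norm of this term is at most $C\eps\lambda\|g_y^\sharp G\|_{\rm op}\|k\|_2\prec Q\theta$. The second Green's function is treated in the same way.

When the derivative falls on a factor $u$ or $\bar u$ of $\phi$, the norm is at most $C\eps\lambda\|u^\sharp\|_\infty\|Gk\|_2$. Now $k$ is, up to a shift and a conjugation, the product of the two Green's functions and of a factor $O_\prec(Q)$. We write $k=k_1+k_2$, where $k_1$ is the restriction of $k$ to the unit balls around the two singular points. Then
$$
\|Gk_1\|_2\le\int|k_1(x)|\,\|g_x\|_2\,dx\prec QL^{1/2}.
$$
By (\ref{eq:local}), $G(y,x)\prec Q(|x-y|^{-1}+\theta)$. Splitting at $|x-y|=1/\theta$, we get $\|k_2\|_2\prec Q(\theta^{-1/2}+\theta L^{1/2})$, and hence $\|Gk_2\|_2\prec Q\theta L^{3/2}$. So this part of the derivative is also $O_\prec(Q\theta)$, and (\ref{eq:conc}) follows.

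\emph{Step 2: factorization.} By (\ref{eq:conc}) and the decay of $T\phi$, we have $\EE\|T\phi-\EE[T\phi]\|_2^2\prec Q\theta L^3$. The deterministic function $e=\EE[T\phi]-(\EE T)(\EE\phi)$ is $O_\prec(Q)$. The transpose $T^t$ is again of the form (\ref{eq:T}), so (\ref{eq:conc}) applies to $T^t\bar e$. Therefore
$$
\|e\|_2^2=\EE\int(\phi-\EE\phi)\big(T^t\bar e-\EE[T^t\bar e]\big)dx\prec Q\theta L^3 .
$$
This proves (\ref{eq:fact}). Since $(\EE T)(\EE\phi)(y)\prec Q\la\eta y\ra^{-n}$, it remains to show that this function is $O_\prec(Q\eps^c)$ in the stated cases. We write $\EE\phi$ as in (\ref{eq:slow}).

\emph{Step 3: charge $\pm2$.} We apply Lemma \ref{lem:cap} with the unit vector $\mp\om_0$, with $v_1=g_y$, and with $v_2$ equal to the second Green's function. By stationarity and isotropy, $\EE|\hat g_y|^2$ is radial, so that $\EE\|\Pi g_y\|_2^2\prec Q\mu^2L$. Together with (\ref{eq:shell}), this gives $(\EE T)(\EE\phi)\prec Q(\mu+\lambda\mu^{-2})$. We take $\mu=\theta$.

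\emph{Step 4: $T^+$ and charge $0$.} Here
$$
(\EE T^+)(\EE\phi)(y)=\eps\,\EE\la\bar g_y,A^wg_{y+s'}\ra,\qquad A(r,\xi)=\Phi(r-\eps s/2)e^{i\xi\cdot s}.
$$
For $0<\mu<1$, let $b(r,\om)=\int_0^\infty e^{-\mu\tau}A(r+\tau\om,\om)d\tau$, so that $-\om\cdot\nabla_rb=A-\mu b$. We have $\|b\|_*\prec Q\mu^{-n_0-1}$. Since $\Phi$ is integrable along lines, we also have $\sup|b|\prec Q$ uniformly in $\mu$. We apply (\ref{eq:GG2}) to the symbol $A-\mu b$ and (\ref{eq:CV}) to $\mu b$. This gives $(\EE T^+)(\EE\phi)\prec Q(\mu+\theta\mu^{-n_0-1})$, and we take $\mu=\theta^{1/(n_0+2)}$.
\end{proof}

\section{Fluctuations of the Wigner Transform of the Field}
\label{sec:wig}

In this section we complete the proof of Theorem \ref{thm:main}. We write $Z=Z^\eps(A)$.

\subsection{Asymptotic Normality}
Let $v=\eps G^*A^wu$. The first two derivatives of $Z$ in the directions $h,h'$ are
\begin{align*}
\DD Z[h]&=-2\eps^{3/2}\Re\la v,V_hu\ra,\\
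\DD^2Z[h,h']&=2\eps^3\Re\la GV_hu,A^wGV_{h'}u\ra+2\eps^2\Re\la v,(V_hGV_{h'}+V_{h'}GV_h)u\ra .
\end{align*}
We have $\|v\|_2\lesssim QL^{3/2}$ and $v(x)=\eps\la g_x,A^wu\ra\prec QL$. The weighted bound for $A^w$ and (\ref{eq:crude}) also give $v(x)\prec\eps^{-C}\la x\ra^{-2}$. Hence $\|v^\sharp\|_3\prec QL^{4/3}$ by (P2), and $\|v^\sharp G\|_{\rm op}\prec QL^{11/6}$ by (\ref{eq:op}). Using (\ref{eq:sharp}) and (\ref{eq:sup}), we obtain
$$
\|\DD Z\|_2\prec Q,\qquad \|\DD^2Z\|_{\rm op}\prec Q\eps^3L^2+Q\eps^2L^{11/6}\lesssim Q\theta .
$$
By Lemma \ref{lem:gauss}, both estimates in (\ref{eq:t2}) will follow once we prove that
\begin{equation}
\label{eq:goal}
\EE[Z^2]=\cV(A)+O_\prec(Q\eps^c).
\end{equation}

\subsection{The Langevin Representation}
Let $b$ be given by (\ref{eq:b}), and let $B=b^w$ and $\psi=M^*Bf$. The envelope of $Bf$ is $\eps(b_0F+O(Q\eps))$. By the multiplier formula of Section \ref{sec:green}, we have $\psi(x)=\beta_\eps(\eps x)e^{i\om_0\cdot x}$, where $\beta_\eps=\beta+O(Q\eps)$ and all derivatives of $\beta_\eps$ are $O(Q)$. Also $\|\psi\|_2\lesssim QL^{3/2}$. Define
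\begin{equation}
\label{eq:j}
j=\Im\big(\bar u\,(Bu-\psi)\big),\qquad h=\eps^{3/2}\rho*j .
\end{equation}

\begin{lemma}
\label{lem:rep}
We have $\|Z+\sk(h)\|_{L^2(\Omega)}\prec Q\eps^c$.
\end{lemma}

\begin{proof}
We apply (\ref{eq:id}) with $u_1=u_2=u$. The boundary term is $\Im\la Bf,u\ra$, and we expand it with (\ref{eq:dyson}). By (\ref{eq:RG}), the last term of (\ref{eq:dyson}) is $\eps\cR(\psi,u)$. Thus
$$
Z=-\sk(h)+X-\EE X,\qquad X=\eps^2\cR(u,u)+\eps^2\Im\cR(\psi,u).
$$
By the Poincar\'e inequality it suffices to show that $\EE\|\DD X\|_2^2\prec Q\eps^c$. There are three contributions.

When the derivative falls on a factor $u$ or $\bar u$, the norm is at most $C\eps^2\lambda\|u^\sharp\|_\infty\|Gk\|_2$, where $k$ is the function against which that factor is integrated. As in (\ref{eq:rem}), $\|k\|_2\prec Q\theta L^{3/2}$. This contribution is $O_\prec(Q\theta)$.

When it falls on $V$ in (R1), the norm is at most $C\eps^2\lambda\|u^\sharp\|_\infty\|K_3^*u_1\|_2\prec Q\eps$, where $u_1\in\{u,\psi\}$.

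When it falls on $\Theta$ in (R2), formula (\ref{eq:Du}) gives $-\eps^{3/2}\rho*T^+\phi$ or the complex conjugate of such a term. Here $s'=0$ and $\phi$ is a monomial. By Proposition \ref{prop:cross}, the mean square norm is $O_\prec(Q\eps^c)$.
\end{proof}

\subsection{The Variance}
Since $Z\prec Q$, Lemma \ref{lem:rep} reduces (\ref{eq:goal}) to the evaluation of the two terms in (\ref{eq:iso}).

We begin with the second one. The function $j$ is a superposition of monomials of charge $0$. Hence $\DD_wj(x)=-\lambda\int k(x,y)\rho(y-w)dy$, where $k$ is a superposition of terms
\begin{equation}
\label{eq:k}
\chi(\eps x)\,\bar U(x+s_2)\,G(x+s_1,y)\,u(y),\qquad U\in\{u,e^{i\om_0\cdot x}\},
\end{equation}
and of their complex conjugates. The second term of (\ref{eq:iso}) is
$$
\eps^4\,\EE\int R(x-x')R(y-y')\,k(x,y)\,k(y',x')\,dx\,dx'dy\,dy'.
$$
We treat $x'-x$ and $y'-y$ as shifts. This expression is then a superposition of terms $\eps^3\EE\int\phi'\,T^\pm\phi$ and of their conjugates, where $\phi$ and $\phi'$ are monomials.

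If both factors $k$ are of the form (\ref{eq:k}), the operator is $T^+$. If both are conjugates, we get the conjugate of such a term. If exactly one is a conjugate, the operator is $T^-$, and the monomials are of the forms $uU$ and $\bar u\bar U$, with charges $\pm2$. In each case, Proposition \ref{prop:cross} and $\|\phi'\|_2\prec QL^{3/2}$ show that the term is $O_\prec(Q\eps^c)$.

The first term of (\ref{eq:iso}) is
$$
\EE\|h\|_2^2=\iint R(s)\,\EE\big[j(r/\eps+s)j(r/\eps)\big]ds\,dr .
$$
We freeze the slow variable of $B$ and $\psi$ at $r$ and apply Lemma \ref{lem:loc}. Up to a total error $O_\prec(Q\eps^c)$, this replaces $j(r/\eps+s)$ by
\begin{align*}
&-\Im(\bar\alpha\beta)+\Im\int\big(\bar\alpha\,(b(r,\om)-b_0)+\bar\beta\big)e^{i(\om-\om_0)\cdot s}\zeta_r(d\om)\\
&\qquad+\frac1{2i}\iint\big(b(r,\om)-b(r,\om')\big)e^{i(\om-\om')\cdot s}\zeta_r(d\om)\bar\zeta_r(d\om').
\end{align*}
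The last term is centered because $b$ is real. The three terms therefore lie in the Wiener chaoses of orders zero, one, and two, and they are orthogonal. Their correlation functions in $s$ are
\begin{gather*}
\big(\Im(\bar\alpha\beta)\big)^2,\qquad \frac12\int\big|\alpha(b-b_0)+\beta\big|^2\cos\big((\om-\om_0)\cdot s\big)I\,d\om,\\
\frac14\iint\big(b(r,\om)-b(r,\om')\big)^2e^{i(\om-\om')\cdot s}I(r,\om)I(r,\om')\,d\om\,d\om'.
\end{gather*}
Integration against $R(s)\,ds\,dr$ gives (\ref{eq:V}). This proves (\ref{eq:goal}) and Theorem \ref{thm:main}. \qed

\section{The Intensity Correlation Function}
\label{sec:int}

We now prove Theorem \ref{thm:C2}. Put $\mu=\sqrt a$ and $A(r)=\mu^3\varphi(\mu r)$, so that $W^\eps(A)=\int\varphi J^\eps$. Theorem \ref{thm:main} applies with uniform constants, and its errors are $O(\eps^{c_0})=O(\mu^2)$. It is thus enough to find the limits of $\mathcal I$ and of $\cV(A)/\mu$.

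We use the classical Hilbert expansion in the variable $y=\mu r$, in which $\cL^*=-\mu\,\om\cdot\nabla_y+\mu^2+\Sigma-\cP$. The operator $\cP$ is compact, and its kernel is symmetric and positive almost everywhere. Hence $\Sigma-\cP$ is invertible on continuous functions with zero mean. It preserves parity, and $(\Sigma-\cP)\om=\Sigma_{\rm tr}\om$ by isotropy.

Let $w=\cG*\varphi$ and $w_1=\om\cdot\nabla w/\Sigma_{\rm tr}$. Define $w_2$ and $w_3$, with zero mean in $\om$, by
$$
(\Sigma-\cP)w_2=\varphi-w+\om\cdot\nabla w_1,\qquad (\Sigma-\cP)w_3=\om\cdot\nabla w_2-w_1 .
$$
The first right-hand side is even in $\om$, and it has zero mean because $(1-D\Delta)w=\varphi$. The second is odd. We then have $\cL^*(w+\mu w_1+\mu^2w_2+\mu^3w_3)=\mu^2\varphi+O(\mu^4)$. The inverse of $\cL^*$ has norm at most $\mu^{-2}$, so that, uniformly,
$$
b=\mu w+\mu^2\,\om\cdot\nabla w/\Sigma_{\rm tr}+O(\mu^3).
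$$
From (\ref{eq:alpha}) and (\ref{eq:b}) we get, with errors in $L^2\cap L^\infty(dy)$,
$$
\alpha=-\mu F_0/\sigma+O(\mu^2),\qquad \beta=-\mu^2wF_0/\bar\sigma+O(\mu^3).
$$

Next, let $I_0=N/(4\pi)$ and $I_1=-\om\cdot\nabla I_0/\Sigma_{\rm tr}$, and solve
$$
(\Sigma-\cP)I_2=P(\om,\om_0)S/\Sigma-I_0-\om\cdot\nabla I_1 .
$$
This is possible because $(1-D\Delta)N=S$. Then $\cL(I_0+\mu I_1+\mu^2I_2-I)=O(\mu^3)$, and hence $I=N/(4\pi)+O(\mu)$ in $L^2\cap L^\infty$. This gives the limit of the mean.

We insert these expansions in (\ref{eq:V}), using $dr=\mu^{-3}dy$ and
$$
\iint P(\om,\om')\big((\om-\om')\cdot e\big)^2d\om\,d\om'=\frac{8\pi}3\Sigma_{\rm tr}|e|^2,\qquad e\in\RR^3 .
$$
The third term of (\ref{eq:V}) is $O(\mu^3)$, and the first two give
$$
\frac{\cV(A)}\mu\longrightarrow2\pi\int\big(DN^2|\nabla w|^2+SNw^2\big)dy .
$$
Finally, $D|\nabla w|^2=\frac D2\Delta(w^2)-w^2+w\varphi$ and $\frac D2\Delta(N^2)-N^2+SN=D|\nabla N|^2$. After an integration by parts, the limit becomes $2\pi\int(N^2w\varphi+D|\nabla N|^2w^2)dy$. This is the quadratic form with kernel (\ref{eq:K}). \qed

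\section{The Coherent Backscattering Cone}
\label{sec:cbs}

We now prove Theorem \ref{thm:cbs}. By (\ref{eq:slow}), $\EE\mathcal S^\eps(q)$ is the integral of $e^{2i\om_0\cdot x}$ against a smooth function of $\eps x$. Repeated integration by parts shows that it tends to zero.

Let $v=M(e^{i\eps q\cdot x}f)$. Since $q\perp\om_0$, this function is $e^{i\om_0\cdot x}$ times a slowly varying envelope equal to $e^{iq\cdot r}\alpha(r)+O(\eps)$. We apply (\ref{eq:dyson}) with $\psi=\bar v$. The remainder is treated as in Lemma \ref{lem:rep}; the monomials now have charge $2$, which Proposition \ref{prop:cross} allows. Therefore
$$
\EE|\mathcal S^\eps(q)|^2=\EE|\sk(h)|^2+o(1),\qquad h=\eps^{3/2}\rho*(vu).
$$

By Lemma \ref{lem:loc}, the first term of (\ref{eq:iso}) converges to
$$
\iint|\alpha(r)|^2\hat R(\om+\om_0)\,\mathcal I(r,d\om)\,dr=\hat R(2\om_0)\int|\alpha|^4dr+\Lambda(0).
$$
By (\ref{eq:Du}), the second term is
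\begin{equation}
\label{eq:coop}
\eps^3\iint R(s)R(s')\,\EE\int\phi'(y)\,T^-\phi(y)\,dy\,ds\,ds',
\end{equation}
where $\phi(x)=u(x)\bar v(x+s)$ and $\phi'(y)=v(y)\bar u(y+s')$. These monomials have charge $0$. This is the one case in which Proposition \ref{prop:cross} does not give a small bound.

By (\ref{eq:fact}), we may replace $\phi'$, $T^-$, and $\phi$ in (\ref{eq:coop}) by their expectations. By Lemma \ref{lem:loc}, the envelopes $\Phi$ of $\EE\phi$ and $\Phi'$ of $\EE\phi'$ converge in $L^1\cap L^\infty$ to
$$
|\alpha|^2e^{-iq\cdot r-i\om_0\cdot s}\qquad\mbox{and}\qquad|\alpha|^2e^{iq\cdot r-i\om_0\cdot s'}.
$$
Moreover $(\EE T^-)(\EE\phi)(y)=\eps\,\EE\la g_{y+s'},A^wg_y\ra$ with $A=\Phi(r-\eps s/2)e^{-i\xi\cdot s}$, and this quantity is given by (\ref{eq:GG1}). After integration in $s$ and $s'$, we find that (\ref{eq:coop}) converges to
$$
\iint e^{iq\cdot r}|\alpha|^2P(\om,\om_0)\,(\cL^*)^{-1}\big[e^{-iq\cdot r}|\alpha|^2\hat R(\cdot+\om_0)\big]d\om\,dr=\Lambda(q).
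$$

We have $\Lambda(0)>0$ because $\alpha\ne0$, $\cL^{-1}$ is positive, and $P>0$ almost everywhere. For the decay, we take the Fourier transform in $r$, with dual variable $k$. The solution of $(ik\cdot\om+a+\Sigma-\cP)g=P(\cdot,\om_0)$ is bounded by $C/a$, and hence by $C(1+\Sigma/a)|a+\Sigma+ik\cdot\om|^{-1}$. Its norm in $L^1(\Sp)$ tends to zero as $|k|\to\infty$. Plancherel's formula and dominated convergence then give $\Lambda(q)\to0$. \qed

\section{Conclusions}

We have determined the size, the law, and the covariance of the fluctuations of the smoothed Wigner transform for the three-dimensional Helmholtz equation. This gives the asymptotic signal-to-noise ratio of measurements averaged over one or many mean free paths. The Gaussian summation rule enters only through the strength of a local noise. The transport of this noise creates the long-range intensity correlation, and the one crossed term that survives creates the backscattering cone.

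The proof assumes an isotropic Gaussian medium with finite range of dependence, a smooth volume source, and an absorption length of at most $\eps^{-c_0}$ mean free paths. We have not optimized $c_0$. Slabs without absorption, and the universal conductance fluctuations, which are of higher order in $1/(k_0\ell)$, are not covered.

\appendix

\section{Proof of Proposition \ref{prop:ap}}
\label{app}

We first prove the rough bound (\ref{eq:crude}). We then prove a sharp bound on $G$ when absorption is slightly stronger than scattering, transfer its consequences to $\eta=\eps a$, and finally estimate $u$.

\begin{lemma}
\label{lem:crude}
The bound (\ref{eq:crude}) holds uniformly for $\eps^2\le\eta\le1$.
\end{lemma}

\begin{proof}
This is a Combes--Thomas estimate with polynomial weights. By stationarity we take $y=0$. Fix $n\ge1$, $\nu\in(0,1)$, and a small constant $c_1$. For a large constant $C$, put
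$$
\ell_*=(CnN_\nu^{1/2}/\eta)^{1/(1-\nu/2)},\qquad \mu(x)=\frac n{\ell_*+|x|}.
$$
Then $\mu(1+|V|)^{1/2}\le c_1\eta$. The weight $w=\min\{(1+|x|/\ell_*)^n,K\}$ satisfies $|\nabla w|\le\mu w$ and $|\nabla(\mu w)|\le2\mu w$.

Let $v\in C_c^\infty$ and $k=(H-z)v$. The imaginary part of $\la w^2v,k\ra$ and the real part of $\la\mu^2w^2v,k\ra$ give
$$
\eta\|wv\|_2\le\|wk\|_2+2\|\mu w\nabla v\|_2,\qquad \|\mu w\nabla v\|_2\lesssim\|wk\|_2+c_1\eta\|wv\|_2 .
$$
Hence $\|wv\|_2\lesssim\eta^{-1}\|wk\|_2$. This extends to the domain of $H$ by density, and we let $K\to\infty$.

Let $e(x)=\chi(x)/(4\pi|x|)$, where $\chi\in C_c^\infty(B(0,1))$ equals one near the origin. Then $k=\delta_0-(H-z)e$ is supported in the unit ball, $\|k\|_2\lesssim N_\nu$, and $g_0=e+v$ with $v=Gk$. Interior elliptic regularity gives
$$
|v(x)|\lesssim\|v\|_{L^2(B(x,1))}+\|\Delta v\|_{L^2(B(x,1))}\lesssim N_\nu^2\la x\ra^\nu\eta^{-1}(1+|x|/\ell_*)^{-n}.
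$$
Since $\nu$ and $n$ are arbitrary, $v(x)\prec\eta^{-1}\la\eta x\ra^{-n}$ for all $n$. This implies (\ref{eq:crude}).
\end{proof}

Let $\eta\le\eta'$ and $K=\eta'/\eta$, and let primes denote quantities at $z'=1+i\eta'$. The resolvent identity gives
\begin{equation}
\label{eq:res}
G=G'\big(1+(z-z')G\big),\qquad g_y=\big(1+(z-z')G\big)g_y',\qquad \|1+(z-z')G\|_{\rm op}\le K,
\end{equation}
and $G(x,y)-G'(x,y)=(z-z')\int g_xg_y'$. Suppose that $G'(x,y)\prec|x-y|^{-1}$. Then $\|g_y'\|_2^2\prec1/\eta'$ by (P1), and therefore
\begin{equation}
\label{eq:step}
\|g_y\|_2^2\prec K/\eta,\qquad G(x,y)\prec|x-y|^{-1}+K .
\end{equation}
We write $\EE G(x,y)=G_{\rm m}(x-y)$. The function $G_{\rm m}$ is radial.

\begin{lemma}
\label{lem:sub}
For each fixed integer $n\ge2$ and for $\eta=\eps^{1-2/n}$, we have $G(x,y)\prec|x-y|^{-1}$.
\end{lemma}

\begin{proof}
We prove the bound for $\eta=\eps^{l/n}$ by induction on $l\le n-2$. The case $l=0$ is Lemma \ref{lem:crude}. At each later step, (\ref{eq:step}) holds with $K=\eps^{-1/n}$, and $\eps/\eta\le K^{-2}$.

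We first estimate the mean. By (\ref{eq:ibp}),
$$
(-\Delta-z)G_{\rm m}=\delta_0+\eps j,\qquad j=\EE[(R\circ G)g_0].
$$
The function $j$ is radial, and $\|j\|_2\prec K(K/\eta)^{1/2}$ by (\ref{eq:step}) and (P2). By Lemma \ref{lem:crude}, the region $|y|>\eps^{-\nu}/\eta$ is negligible for every $\nu>0$. The Cauchy--Schwarz inequality therefore gives $\int|j(y)||y|^{-1}dy\prec K^{3/2}/\eta$. The average of the free Green's function over the sphere of center $x$ and radius $t$ is
$$
\frac1{8\pi t|x|}\int_{|t-|x||}^{t+|x|}e^{i\sqrt z\,\tau}d\tau=O\Big(\frac1{t|x|}\Big).
$$
It follows that $G_{\rm m}(x)\prec(1+\eps K^{3/2}/\eta)|x|^{-1}\lesssim|x|^{-1}$.

We turn to the fluctuations. Suppose that $G(x,y)\prec\Psi|x-y|^{-1}$ for a deterministic $\Psi\ge1$. Every point is at distance at least $|x-y|/2$ from $x$ or from $y$. At that point, one of the two factors of $g_x^\sharp g_y$ is $O_\prec(\Psi/|x-y|)$. By (P2) and (\ref{eq:step}),
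$$
\|\DD G(x,y)\|_2\lesssim\lambda\|g_x^\sharp g_y\|_2\prec\Big(\frac{\eps K}\eta\Big)^{1/2}\frac\Psi{|x-y|}\le\frac{K^{-1/2}\Psi}{|x-y|}.
$$
Thus $\Psi$ can be replaced by $1+K^{-1/2}\Psi$. Starting from $\Psi=\eta^{-2}$, a number of iterations that depends only on $n$ gives the claim.
\end{proof}

From now on $\eta=\eps a$.

\begin{proof}[Proof of (\ref{eq:op}) and (\ref{eq:local})]
We take $\eta'=\eps^{1-2/n}$, so that $K=\eps^{-2/n}/a$. As $n$ is arbitrary, fixed powers of $\eps^{-1/n}$ are absorbed by $\prec$. From (\ref{eq:step}) we get
$$
\|g_y\|_2^2\prec QL,\qquad G(x,y)\prec|x-y|^{-1}+Q,\qquad g_y^\sharp(x)\prec Q .
$$

We have $\|\phi G'\|_{\rm op}^2=\|\phi(\Im G')\bar\phi\|_{\rm op}/\eta'$. We bound the last operator by its Hilbert--Schmidt norm. The Hardy--Littlewood--Sobolev inequality gives
$$
\iint\frac{|\phi(x)|^2|\phi(y)|^2}{|x-y|^2}dx\,dy\lesssim\|\phi\|_3^4 .
$$
Together with Lemma \ref{lem:sub}, (P2), and (\ref{eq:res}), this proves (\ref{eq:op}). Since $\|g_y^\sharp\|_3^3\prec QL$, we obtain $\|g_y^\sharp G\|_{\rm op}\prec QL^{5/6}=Q\theta L$.

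Next, by (\ref{eq:res}),
$$
\|g_x^\sharp g_y\|_2\le\|g_x^\sharp g_y'\|_2+\eta'\|g_x^\sharp G\|_{\rm op}\|g_y'\|_2\prec Q\theta L^{1/2}.
$$
For the first term we have used Lemma \ref{lem:sub} and split the integral at distance $1/\theta$ from $y$. The Poincar\'e inequality then gives $G(x,y)-G_{\rm m}(x-y)\prec Q\theta$.

It remains to compare $G_{\rm m}$ with $G_0$. The radial function $\widehat{RG_{\rm m}}$ and its gradient are $O_\prec(Q)$. Let $\sigma_\eps$ be its value on the unit sphere. We have $\Im\sigma_\eps\ge0$, because $\hat R\ge0$ and $\Im\hat G_{\rm m}\ge0$. Define $\kappa_\eps$, $M_\eps$, and $m^\eps_y$ like $\kappa$, $M$, and $m_y$, with $\sigma_\eps$ in place of $\sigma$. Then $\kappa_\eps-1\prec Q\eps$ and $\Im\kappa_\eps\gtrsim\eta$. Consequently $\|m_0^\eps\|_2\lesssim QL^{1/2}$ and $\|m_0^\eps-G_0\|_\infty\prec Q\eps$. As in (\ref{eq:dyson}),
$$
G_{\rm m}-m_0^\eps=\eps\,m_0^\eps*\EE[(R\circ G-\sigma_\eps)g_0].
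$$
We write
$$
R\circ G-\sigma_\eps=R\circ(G-\EE G)+e_\eps(-i\nabla)(\Delta+1),\qquad e_\eps(\xi)\prec Q\la\xi\ra^{-2}.
$$
By (P3), $\|(\Delta+1)g_0\|_{H^{-2}}\prec Q$. With (P2) this gives $\|(R\circ G-\sigma_\eps)g_0\|_2\prec Q\theta L^{1/2}$. The Cauchy--Schwarz inequality yields $\|G_{\rm m}-m_0^\eps\|_\infty\prec Q\theta$, which completes the proof.
\end{proof}

\begin{proof}[Proof of (\ref{eq:sup})]
The operator $\EE G$ is a Fourier multiplier bounded by $1/\eta$, and $\|\hat f\|_1\lesssim Q\eps$. Hence $|\EE u|\lesssim Q$. By (\ref{eq:crude}) and (\ref{eq:F}), $u(x)\prec\eps^{-C}\la\eta x\ra^{-n}$ for all $n$.

Suppose that $u(x)\prec\Psi$ for a deterministic $\Psi\ge1$. Then $u(x)\prec\Psi\la\eta x\ra^{-n}$ by (P1). Since $\|u^\sharp\|_\infty\lesssim\|u\|_p$ for every $p\ge2$, we also have $\|u^\sharp\|_\infty\prec\Psi$. We will show that
\begin{equation}
\label{eq:improve}
u(x)\prec Q\big(\Psi^{2/3}+\theta\Psi\big),
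\end{equation}
with a power $Q$ that does not depend on $\Psi$.

Let $U(y)=|u(y)|+\|\DD u(y)\|_2$. We have $\|\DD u(y)\|_2\lesssim\lambda\|g_yu^\sharp\|_2$, so that $U(y)\prec Q\Psi$. By the symmetry of $G$ and (P2),
$$
\int\|\DD u(y)\|_2^2\,dy\lesssim\eps\int\|g_w\|_2^2\,u^\sharp(w)^2dw\prec QL^3 .
$$
Thus $\|U\|_2^2\prec QL^3$. We have $m_x^\sharp(y)\lesssim\la x-y\ra^{-1}$. Splitting the integral at $|x-y|=\tau L$ with $\tau=\Psi^{-2/3}$ gives
\begin{equation}
\label{eq:gain}
\eps\|m_x^\sharp U\|_2^2\prec Q\big(\tau\Psi^2+\tau^{-2}\big)\lesssim Q\Psi^{4/3}.
\end{equation}

By (\ref{eq:dyson}) with $f_1=\delta_x$,
$$
u(x)-\EE u(x)=-\lambda\sk\big(\rho*(m_xu)\big)+Y-\EE Y,\qquad Y=\eps\int m_x\,(R\circ G-\sigma)u .
$$
By Meyer's inequality, (\ref{eq:sharp}), and (\ref{eq:gain}), the Skorokhod term is $O_\prec(Q\Psi^{2/3})$. For $Y$ we compute, with $T^+$ defined by (\ref{eq:T}) and $s'=0$,
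$$
\DD Y=-\eps\lambda\,\rho*\big(u\,G(R\circ G-\sigma)m_x\big)-\lambda\int R(s)\,\rho*T^+\big(m_x\,u(\cdot+s)\big)ds .
$$
By (\ref{eq:shell}), the norm of the first term is $O_\prec(Q\theta\Psi)$. For the second, let $t$ be the kernel of $T^+$. Schur's inequality reads
$$
\|T^+\phi\|_2^2\le\int\Big(\int|t(y,w)|dw\Big)\Big(\int|t(y,w)||\phi(w)|^2dw\Big)dy .
$$
The integrals of $|t|$ in each variable are $O_\prec(Q)$, and $\int|R(s)|\,\|m_xu(\cdot+s)\|_2^2ds\lesssim\|m_x^\sharp u\|_2^2$. Two applications of (P2), together with (\ref{eq:gain}), show that the norm of the second term is $O_\prec(Q\Psi^{2/3})$. The Poincar\'e inequality now gives (\ref{eq:improve}).

We choose $c_0$ so small that $Q\theta\lesssim\theta^{1/2}$ in (\ref{eq:improve}), and we iterate from $\Psi=\eps^{-C}$. For each $\nu>0$, a number of steps that depends only on $\nu$ leads to $\Psi\lesssim\eps^{-\nu}Q^3$. This proves (\ref{eq:sup}).
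\end{proof}

\begin{thebibliography}{99}

\bibitem{AAS} O. Agam, A. V. Andreev, and B. Spivak, Statistics of speckle patterns, Phys. Rev. Lett. {\bf 97} (2006), 223901.

\bibitem{AM} E. Akkermans and G. Montambaux, {\it Mesoscopic Physics of Electrons and Photons}, Cambridge University Press, 2007.

\bibitem{AWM} E. Akkermans, P. E. Wolf, and R. Maynard, Coherent backscattering of light by disordered media: analysis of the peak line shape, Phys. Rev. Lett. {\bf 56} (1986), 1471--1474.

\bibitem{AL} M. P. van Albada and A. Lagendijk, Observation of weak localization of light in a random medium, Phys. Rev. Lett. {\bf 55} (1985), 2692--2695.

\bibitem{BLP} G. Bal, I. Langmore, and O. Pinaud, Single scattering estimates for the scintillation function of waves in random media, J. Math. Phys. {\bf 51} (2010), 022903.

\bibitem{BN1} G. Bal and A. Nair, Complex Gaussianity of long-distance random wave processes, arXiv:2402.17107.

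\bibitem{BN2} G. Bal and A. Nair, Long distance propagation of wave beams in paraxial regime, arXiv:2409.09514.

\bibitem{BP} G. Bal and O. Pinaud, Dynamics of wave scintillation in random media, Comm. Partial Differential Equations {\bf 35} (2010), 1176--1235.

\bibitem{BDH} A. Black, R. Drogin, and F. Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, arXiv:2506.06468.

\bibitem{Bog} V. I. Bogachev, {\it Gaussian Measures}, American Mathematical Society, 1998.

\bibitem{Cha} S. Chatterjee, Fluctuations of eigenvalues and second order Poincar\'e inequalities, Probab. Theory Related Fields {\bf 143} (2009), 1--40.

\bibitem{Chen} T. Chen, Convergence in higher mean of a random Schr\"odinger to a linear Boltzmann evolution, Commun. Math. Phys. {\bf 267} (2006), 355--392.

\bibitem{DFG} M. Duerinckx, J. Fischer, and A. Gloria, Scaling limit of the homogenization commutator for Gaussian coefficient fields, arXiv:1910.04088.

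\bibitem{EKYY} L. Erd\H os, A. Knowles, H.-T. Yau, and J. Yin, Delocalization and diffusion profile for random band matrices, Commun. Math. Phys. {\bf 323} (2013), 367--416.

\bibitem{ESY} L. Erd\H os, M. Salmhofer, and H.-T. Yau, Quantum diffusion of the random Schr\"odinger evolution in the scaling limit, Acta Math. {\bf 200} (2008), 211--277.

\bibitem{EY} L. Erd\H os and H.-T. Yau, Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation, Comm. Pure Appl. Math. {\bf 53} (2000), 667--735.

\bibitem{FKLS} S. Feng, C. Kane, P. A. Lee, and A. D. Stone, Correlations and fluctuations of coherent wave transmission through disordered media, Phys. Rev. Lett. {\bf 61} (1988), 834--837.

\bibitem{GS09} J. Garnier and K. S\o lna, Coupled paraxial wave equations in random media in the white-noise regime, Ann. Appl. Probab. {\bf 19} (2009), 318--346.

\bibitem{GS16} J. Garnier and K. S\o lna, Fourth-moment analysis for wave propagation in the white-noise paraxial regime, Arch. Ration. Mech. Anal. {\bf 220} (2016), 37--81; arXiv:1410.6907.

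\bibitem{GK} Y. Gu and T. Komorowski, Gaussian fluctuations from random Schr\"odinger equation, arXiv:2005.14591.

\bibitem{KPR} T. Komorowski, S. Peszat, and L. Ryzhik, Limit of fluctuations of solutions of Wigner equation, Commun. Math. Phys. {\bf 292} (2009), 479--510.

\bibitem{KR} T. Komorowski and L. Ryzhik, Fluctuations of solutions to Wigner equation with an Ornstein--Uhlenbeck potential, Discrete Contin. Dyn. Syst. Ser. B {\bf 17} (2012), 871--914.

\bibitem{NP} I. Nourdin and G. Peccati, {\it Normal Approximations with Malliavin Calculus}, Cambridge University Press, 2012.

\bibitem{NPR} I. Nourdin, G. Peccati, and G. Reinert, Second order Poincar\'e inequalities and CLTs on Wiener space, J. Funct. Anal. {\bf 257} (2009), 593--609.

\bibitem{Nua} D. Nualart, {\it The Malliavin Calculus and Related Topics}, 2nd ed., Springer, 2006.

\bibitem{PS} R. Pnini and B. Shapiro, Fluctuations in transmission of waves through disordered slabs, Phys. Rev. B {\bf 39} (1989), 6986--6994.

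\bibitem{RS} M. Reed and B. Simon, {\it Methods of Modern Mathematical Physics II}, Academic Press, 1975.

\bibitem{SC} M. J. Stephen and G. Cwilich, Intensity correlation functions and fluctuations in light scattered from a random medium, Phys. Rev. Lett. {\bf 59} (1987), 285--287.

\bibitem{WM} P. E. Wolf and G. Maret, Weak localization and coherent backscattering of photons in disordered media, Phys. Rev. Lett. {\bf 55} (1985), 2696--2699.

\bibitem{Zw} M. Zworski, {\it Semiclassical Analysis}, American Mathematical Society, 2012.

\bibitem{ZS} A. Yu. Zyuzin and B. Z. Spivak, Langevin description of mesoscopic fluctuations in disordered media, Sov. Phys. JETP {\bf 66} (1987), 560--566.

\end{thebibliography}
\end{document}
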